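\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,urlcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{{\mathbf R}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Rc}{{\rm Ric}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\id}{{\rm id}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\mg}{{\sf m}}
\newcommand{\Lin}{{\mathcal L}}
\newcommand{\Def}{{\mathcal D}}
\newcommand{\Bad}{{\mathcal B}}
\newcommand{\Ha}{{\mathcal H}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\newcommand{\fr}{\penalty-20\null\hfill$\blacksquare$}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Failure of splitting for Geroch--Traschen metrics]
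{The Lorentzian splitting theorem fails for continuous Geroch--Traschen metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 MSC Classification Primary: 83C75. Secondary: 53C50, 53C24, 46T30.}

\begin{abstract}
We show that in every dimension $n\ge4$ the Lorentzian splitting theorem is false for continuous metrics with square-integrable derivatives. This answers a question of Braun, Gigli, McCann, Ohanyan and S\"amann. Our example is globally hyperbolic, has timelike Ricci curvature as large as desired, and contains exactly one complete timelike line. It is smooth outside a closed set of zero $(n-2)$-dimensional Hausdorff measure. It comes from a general construction which, by a uniformly small change of any given metric on a relatively compact set, enforces the strong and dominant energy conditions there. The theorems of Hawking, Penrose and Bonnet--Myers and the positive mass theorem fail in this regularity as well.
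\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In general relativity, the attractive nature of gravity is expressed by inequalities for the Ricci curvature of spacetime. These energy conditions have strong global consequences. They force singularities to form \cite{Penrose,HawkingEllis} and isolated systems to have nonnegative mass \cite{SchoenYau}. If a single observer maximizes proper time forever, they force the whole universe to be a static product. Since the field equations admit shocks, shells and impulsive waves, one wants to know how rough the metric may be before these consequences are lost. Geroch and Traschen \cite{GerochTraschen} singled out the natural class in which to ask: for metrics with square-integrable first derivatives, the curvature is a distribution which depends stably on the metric.

The smooth splitting theorem is due to Eschenburg \cite{Eschenburg}, Galloway \cite{Galloway} and Newman \cite{Newman}. Braun, Gigli, McCann, Ohanyan and S\"amann found an elliptic proof \cite{BGMOS24} and used it to reach globally hyperbolic $C^1$ metrics \cite{BGMOS25}. In the outlook of \cite{BGMOS25} they ask whether the theorem persists for continuous Geroch--Traschen metrics. Related results have been moving in the same direction. Graf \cite{Graf} proved the theorems of Hawking and Penrose for $C^1$ metrics. Hawking's theorem was extended to Lipschitz metrics by Calisti, Graf, Hafemann, Kunzinger and Steinbauer \cite{CGHKS}, and to H\"older metrics with $L^p$ curvature by Kunzinger, Reintjes, Steinbauer and Vega-Gonz\'alez \cite{KRSV}. Braun and S\'alamo Candal \cite{BraunSalamo} obtained the Bonnet--Myers and d'Alembert comparison theorems for Lipschitz metrics, together with the timelike measure contraction property of Cavalletti and Mondino \cite{CavallettiMondino}.

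In Riemannian signature the Geroch--Traschen class has already been reached. Mondino and Ryborz \cite{MondinoRyborz} showed that, under a volume growth assumption, distributional and synthetic lower Ricci bounds agree in this class, so that Gigli's splitting theorem \cite{Gigli} applies. We show that the Lorentzian answer is the opposite one.

We first fix terminology. A {\bf Geroch--Traschen spacetime} is a smooth, connected, second countable $n$-manifold $M$ with a time oriented metric $g\in C^0\cap W^{1,2}_{loc}$ of signature $(+,-,\ldots,-)$. Its Ricci tensor $\Rc$ and its Einstein tensor $G=\Rc-\frac12(\tr_g\Rc)g$ are distributions. Causal curves are locally Lipschitz. The time separation $\ell(x,y)$ is the supremum of the lengths of future directed causal curves from $x$ to $y$. The spacetime is {\bf globally hyperbolic} if it is non-totally imprisoning and has compact causal diamonds. By S\"amann \cite[\S5]{Saemann}, this holds as soon as there is a Cauchy hypersurface. As in \cite{BGMOS25}, a {\bf complete timelike line} is a map $\gamma:\R\to M$ with
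\[
\ell(\gamma_s,\gamma_t)=t-s\qquad\forall s<t.
\]

\begin{definition}[Energy conditions; distributionally]\label{D:EC}
We say that $\Rc\ge K$ {\bf timelike distributionally} if $\Rc(X,X)-Kg(X,X)$ is a nonnegative distribution for every smooth timelike vector field $X$. The case $K=0$ is the {\bf strong energy condition}. The {\bf dominant energy condition} holds if $G(X,Y)$ is a nonnegative distribution for all smooth future directed timelike vector fields $X,Y$.
\end{definition}

Below, $\Ha^{n-2}$ denotes Hausdorff measure, and norms refer to an auxiliary Riemannian metric.

\begin{theorem}[A line which does not split its spacetime]\label{T:line}
Let $n\ge4$ and $K\ge0$. Then $M=\R\times{\mathbf T}^{n-1}$ carries a globally hyperbolic Geroch--Traschen metric $g$ such that:
\begin{itemize}
\item[-] $\Rc\ge K$ timelike distributionally, and the dominant energy condition holds;
\item[-] outside a closed set $S$ with $\Ha^{n-2}(S)=0$, the metric is smooth and $\Rc(X,X)>0$ for all causal $X\neq0$;
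\item[-] $\gamma_t:=(t,0)$ is a complete timelike line, with $g(\gamma',\gamma')=1$;
\item[-] up to shifts of its parameter, $\gamma$ is the only complete timelike line.
\end{itemize}
\end{theorem}

Every point of a Lorentzian product lies on a complete timelike line. So $(M,\ell)$ is not the product of $\R$ with any metric space. Nor does the tensor $g$ split on any open set where it is smooth, since its Ricci curvature is positive there. The example comes from the construction behind our second result.

\begin{theorem}[Energy conditions can be enforced by uniformly small changes]\label{T:dense}
Let $(M,g_0)$ be a smooth spacetime of dimension $n\ge4$, let $U\subset M$ be open and relatively compact, and let $K\ge0$ and $\eps>0$. There are a Geroch--Traschen metric $g$ on $M$ and a relatively closed set $S\subset U$ with $\Ha^{n-2}(S)=0$ such that:
\begin{itemize}
\item[-] $g=g_0$ outside $U$, and $|g-g_0|\le\eps$;
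\item[-] on $U\setminus S$ the metric $g$ is smooth, and all future causal $X,Y\ne0$ satisfy
\[
\Rc(X,X)>K|X|^2,\qquad G(X,Y)>K|X||Y|;
\]
\item[-] $g$ satisfies the strong and dominant energy conditions on $U$, and on all of $M$ if $g_0$ satisfies them at the points of $M\setminus U$.
\end{itemize}
\end{theorem}

\begin{corollary}[Collapse without singularities; negative mass]\label{C:physics}
For $n\ge4$ there are globally hyperbolic Geroch--Traschen spacetimes of each of the following kinds which satisfy the strong and dominant energy conditions.
\begin{itemize}
\item[(i)] $M=\R\times{\mathbf T}^{n-1}$. The metric is a smooth contracting dust cosmology near the Cauchy surface $\{t=0\}$, and is the flat product metric for $|t|\ge1$.
\item[(ii)] $M=\R^n$. The metric is smooth near a closed trapped surface, and is Minkowskian outside a compact subset of $\{|t|\le1\}$.
\item[(iii)] $M=\R\times\R^{n-1}$. Outside the product of $\R$ with a ball, the metric is the Schwarzschild metric of negative mass.
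\end{itemize}
\end{corollary}

In (i) and (ii), an inextendible causal curve which is geodesic for $|t|>1$ is complete at both ends. The singularities predicted by Hawking and Penrose therefore do not form.

\begin{remark}[Distributional versus synthetic bounds]{\rm
For $K>0$, Theorem~\ref{T:line} violates the Bonnet--Myers bound on the timelike diameter. That bound holds for Lipschitz metrics \cite{BraunSalamo} and for the synthetic spaces of \cite{CavallettiMondino}. Hence the theorem of Mondino and Ryborz has no Lorentzian counterpart for $n\ge4$.
}\fr\end{remark}

\begin{remark}[Independence of the class of curves]{\rm
For continuous metrics, $\ell$ may depend on the class of curves used to define it; see Chru\'sciel and Grant \cite{ChruscielGrant}. This plays no role here. In the proof of Theorem~\ref{T:line}, upper bounds for $\ell$ hold for all Lipschitz causal curves, while lower bounds use only piecewise straight timelike curves.
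}\fr\end{remark}

The mechanism rests on the noncompactness of the Lorentz group. A distributional energy condition is tested on vector fields which are bounded in the given charts. But a change of coordinates can keep the metric uniformly close to Minkowski's while its derivative, along most of a null plane, is an arbitrarily large null rotation (Lemma~\ref{L:corrugation}). Now place negative null dust on that plane, together with a small positive pressure. The pressure confines the violation of the energy conditions to a narrow cone of directions, and the null rotation makes the vectors in this cone very long. Measured on bounded vectors, the violation almost disappears (Lemma~\ref{L:algebra}).

We use this to build a linearized gravitational field whose energy is positive everywhere except near a family of null planes, where it is hidden (Proposition~\ref{P:pattern}). The change of coordinates is expensive in $W^{1,2}$. We therefore use it only inside thin timelike tubes, into which a Newtonian potential has first swept all negative energy (Proposition~\ref{P:tube}). Covering by such potentials halves the total violation (Proposition~\ref{P:stage}). When this is iterated, each point suffers the strain of a coordinate change essentially only once, which keeps the limit continuous (Theorem~\ref{T:iteration}). The line is then obtained by letting the lapse have a very flat cusp along a time axis (Section~\ref{S:nosplit}).

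Several ideas are borrowed. Iterated corrugation goes back to Nash \cite{Nash}. Maps of small strain with slowly winding derivative appear in John \cite{John} and in Calabi and Hartman \cite{CalabiHartman}. Concentration on thin tubes is modelled on the Mikado flows of Daneri and Sz\'ekelyhidi \cite{DaneriSzekelyhidi} and the intermittent constructions of Buckmaster and Vicol \cite{BuckmasterVicol}. Lohkamp's density theorem for Riemannian metrics of negative Ricci curvature \cite{Lohkamp} is a model both for Theorem~\ref{T:dense} and for the use of overlapping local deformations.

\section{Tensor distributions and the energy margin}\label{S:prelim}

Throughout, $n\ge4$ and $d:=n-1$. The letters $c,C$ denote positive constants depending only on $n$, which may change from line to line. On $\R^n=\R\times\R^d$ we write $x=(t,\vec x)$, $\rho=|\vec x|$ and $\eta=dt^2-|d\vec x|^2$. Bilinear forms carry the operator norm, and $\p$ denotes coordinate derivatives.

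In a chart, both $\Rc$ and $G$ have the form
\begin{equation}\label{structure}
a(g)\,\p^2g+b(g)\,\p g\,\p g
=\p\big(a(g)\,\p g\big)+\big(b(g)-a'(g)\big)\,\p g\,\p g,
\end{equation}
where $a,b$ are smooth functions. The right side defines them as distributions for Geroch--Traschen metrics \cite{GerochTraschen,LeFlochMardare}. It is continuous under convergence in $C^0_{loc}\cap W^{1,2}_{loc}$. If in addition $g\in W^{2,1}_{loc}$, it is the locally integrable function on the left.

Let $b$ be a Lorentzian form and $R$ a symmetric form on a Euclidean vector space. Put $R^b:=R-\frac12(\tr_bR)b$. The {\bf energy margin} of $R$ is
\[
\mg_b(R):=\min_{X,Y}\ \min\{R(X,X),\,R^b(X,Y)\},
\]
where $X,Y$ range over $b$-causal vectors of Euclidean norm one in the same half of the cone. For a metric $g$ we abbreviate $\mg(g):=\mg_g(\Rc^g)$. A smooth metric satisfies both energy conditions exactly when $\mg(g)\ge0$.

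On $\R^n$ we allow margins to be computed in any Euclidean norm within a factor two of the standard one. This norm may vary from point to point, and no constant will depend on its choice. For a covector $\xi$ put
\[
R_\xi:=\xi^2-\frac{\eta^{-1}(\xi,\xi)}{n-2}\,\eta,\qquad\text{so that}\qquad (R_\xi)^\eta=\xi^2 .
\]
The form $B:=R_{dt}$ is the Ricci tensor of dust at rest.

\begin{lemma}[Properties of the margin]\label{L:margin}
There is $c_0\in(0,\frac1{10})$, depending only on $n$, such that whenever $|b-\eta|\le c_0$ and $|b'-\eta|\le c_0$:
\begin{itemize}
\item[(i)] $\mg_b$ is superadditive and positively homogeneous, and $|\mg_b(R)|\le C|R|$;
\item[(ii)] $|\mg_b(R)-\mg_{b'}(R)|\le C|b-b'||R|$;
\item[(iii)] if $\mg_b(R)\ge0$ and $L$ is invertible, then $\mg_{L^*b}(L^*R)\ge c|L^{-1}|^{-2}\mg_b(R)$;
\item[(iv)] $\mg_b(B)\ge c$. Also $\mg_\eta(\xi^2)\ge0$ for every null covector $\xi$, and $\mg_\eta(\xi_0^2+\xi_1^2+\xi_2^2)>0$ for pairwise independent null covectors $\xi_0,\xi_1,\xi_2$.
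\end{itemize}
\end{lemma}

\begin{proof}
(i) holds because $\mg_b$ is a minimum of uniformly bounded linear functionals. For (ii), the implicit function theorem gives $L$ with $L^*b=b'$ and $|L-I|\le C|b-b'|$. It matches the two causal cones, and $|R^b-R^{b'}|\le C|b-b'||R|$. For (iii), note that $(L^*R)^{L^*b}=L^*(R^b)$ and $|LX|\ge|X|/|L^{-1}|$.

For (iv), let $X,Y\neq0$ be future causal for $\eta$. Then $B(X,X)\ge\frac{n-3}{n-2}\,dt(X)^2$ and $B^\eta(X,Y)=dt(X)dt(Y)$. So $\mg_\eta(B)\ge c$, and (ii) gives the first claim after decreasing $c_0$. If $\xi$ is null, then $\xi^2$ is traceless and $\xi(X)\xi(Y)\ge0$. Finally, each of $X$ and $Y$ is annihilated by at most one $\xi_i$, so $\sum_i\xi_i(X)\xi_i(Y)>0$.
\end{proof}

\begin{lemma}[Passing the energy conditions to a limit]\label{L:closed}
Let $g_k\to g$ in $C^0_{loc}\cap W^{1,2}_{loc}$, with $g_k\in W^{2,1}_{loc}$, and let $K\ge0$. If $(K-\mg(g_k))_+\to0$ in $L^1_{loc}$, then
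\[
\Rc^g(X,X)\ge K|X|^2,\qquad G^g(X,Y)\ge K|X||Y|
\]
as distributions, for all smooth future directed $g$-timelike $X,Y$.
\end{lemma}

\begin{proof}
On the support of a nonnegative test density, $X$ and $Y$ are $g_k$-timelike for large $k$. There $\Rc^{g_k}(X,X)\ge\mg(g_k)|X|^2$ and $G^{g_k}(X,Y)\ge\mg(g_k)|X||Y|$ almost everywhere. Integrate, and pass to the limit using \eqref{structure}.
\end{proof}

Call a smooth metric $g$ on an open subset of $\R^n$ {\bf $\theta$-flat} at $x$ if $|\p^j(g-\eta)(x)|\le\theta$ for $j=0,1,2$. Let $\Lin$ be the linearization of the Ricci tensor at $\eta$, and let $\Box=\p_t^2-\Delta$.

\begin{lemma}[Perturbing the Ricci tensor]\label{L:perturb}
\ \begin{itemize}
\item[(i)] At a point where $g$ is $\theta$-flat and $\theta+|h|\le c_0$,
\begin{align*}
|\Rc^{g+h}-\Rc^g-\Lin h|\le{}&C\big(|h||\p^2h|+|\p h|^2\big)\\
&+C\theta\big(|h|+|\p h|+|\p^2h|\big).
\end{align*}
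\item[(ii)] If $\xi$ is a constant covector and $\eta^{-1}(\xi,d\phi)\equiv0$, then
\[
\Lin(2\phi R_\xi)=-(\Box\phi)R_\xi .
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) follows from the left side of \eqref{structure}. For (ii), recall that
\[
2(\Lin h)_{ij}=-\Box h_{ij}+\p_i\p^k(h^\eta)_{kj}+\p_j\p^k(h^\eta)_{ki}.
\]
For $h=2\phi R_\xi$ the tensor $h^\eta=2\phi\,\xi^2$ is divergence free.
\end{proof}

\section{Small strain permits large null rotations}\label{S:gauge}

Put $u=(t-x^1)/\sqrt2$, $v=(t+x^1)/\sqrt2$, $y=x^2$ and $z=x^3$. Then $\eta=2\,du\,dv-dy^2-dz^2-\cdots$, where the dots stand for the remaining $n-4$ coordinates. The {\bf null rotations}
\[
\Lambda_q:(u,v,y)\mapsto(u,\ v+qy+\tfrac12q^2u,\ y+qu),\qquad q\in\R,
\]
fix all other coordinates and form a one-parameter group of Lorentz transformations. Let $\Pi$ be the null plane $\{u=z=0\}$.

\begin{lemma}[Corrugation along a null plane]\label{L:corrugation}
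Let $a,\delta\in(0,1)$. There are a smooth $1$-periodic function $p$ and a smooth family $(\Theta_s)_{s\in[0,1]}$ of diffeomorphisms of $\R^n$, with $\Theta_0=\id$, such that:
\begin{itemize}
\item[(i)] $\Theta_s-\id$ has only $v$- and $y$-components. They depend only on $(s,u,y,z)$, are $1$-periodic in $y$, and vanish unless $|u|,|z|<\frac14$;
\item[(ii)] $|\Theta_s^*\eta-\eta|\le a$ everywhere;
\item[(iii)] $\p\Theta_s=\Lambda_{sp(y)}$ on $\Pi$;
\item[(iv)] the set $\{y\in[0,1]:\delta p(y)^2<2\}$ has measure at most $\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $\chi\in C_c^\infty((-\frac14,\frac14)^2)$ equal to one near the origin, and let $f(y)=\frac1{2\pi}\sin2\pi y$. For $\beta\in[0,1]$ and positive integers $k$, define
\begin{align*}
\Xi_\beta(x)&:=x+\chi(u,z)\Big[\big(\beta f(y)+\tfrac12\beta^2f'(y)^2u\big)\p_v+\beta f'(y)u\,\p_y\Big],\\
\Xi_{\beta,k}(x)&:=k^{-1}\Xi_\beta(kx).
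\end{align*}
Then $|\p\Xi_{\beta,k}-I|\le C\beta$. The map $\Xi_{\beta,k}$ preserves $u$ and $z$, and is the identity unless $|u|,|z|<1/(4k)$. On $\Pi$ it also preserves $y$, and its derivative there is $\Lambda_{\beta\cos2\pi ky}$.

Fix $\beta>0$ so small that $|\p\Xi_{s\beta,k}-I|\le\frac12$ for all $s\in[0,1]$, so that these maps are diffeomorphisms. We also require
\begin{equation}\label{one step}
|b-\eta|\le\beta\quad\Longrightarrow\quad|(\p\Xi_{s\beta,k})^*b-\eta|\le a .
\end{equation}
Starting from $\Theta^0_s=\id$, define $\Theta^J_s:=\Theta^{J-1}_s\circ\Xi_{s\beta,k_J}$. Here $k_1=1$, and the integers $k_J\ge2k_{J-1}$ will be chosen inductively. Whatever the choice, (i) holds. By the group property, so does (iii), with
\[
p=p_J:=\beta\sum_{j=1}^J\cos2\pi k_jy .
\]

Suppose $\Theta_s^{J-1}$ satisfies (ii). The tensor $(\Theta_s^{J-1})^*\eta$ equals $\eta$ on $\Pi$, and by (i) it is uniformly continuous in $(s,x)$. For large $k_J$ it is thus within $\beta$ of $\eta$ on the set $\{|u|,|z|\le1/(4k_J)\}$. The map $\Xi_{s\beta,k_J}$ preserves this set, so \eqref{one step} gives (ii) for $\Theta_s^J$ on it. Elsewhere $\Theta_s^J=\Theta_s^{J-1}$. Hence (ii) holds for every $J$.

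The central limit theorem of Salem and Zygmund \cite{SalemZygmund} states that for integers with $k_{j+1}\ge2k_j$, the law of $\sqrt{2/J}\sum_{j\le J}\cos2\pi k_jy$ under Lebesgue measure on $[0,1]$ tends to the standard Gaussian. Thus $|p_J|\to\infty$ in measure, and (iv) holds for large $J$.
\end{proof}

\section{Negative energy hides along null planes}\label{S:pattern}

For $\delta\in(0,1)$ consider the form
\[
A:=\delta R_{dy}-du^2=\delta\,dy^2+\tfrac{\delta}{n-2}\,\eta-du^2 .
\]
It is the Ricci tensor of a small pressure superposed on null dust of negative density. Its margin is of order $-1$, but this improves in a suitable frame.

\begin{lemma}[Null rotations conceal the violation]\label{L:algebra}
For all $q\in\R$ we have $\mg_\eta(\Lambda_q^*A)\ge-C$. If $\delta q^2\ge2$, then $\mg_\eta(\Lambda_q^*A)\ge-C\delta$.
\end{lemma}

\begin{proof}
We have $\Lambda_q^*A=\delta(dy+q\,du)^2+\frac\delta{n-2}\eta-du^2$. If $\delta q^2<2$, this has norm at most $C$. Otherwise $|q|\ge1$, and we write
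\[
\Lambda_q^*A=\tfrac\delta2(q\,du+2\,dy)^2+\big(\tfrac12\delta q^2-1\big)du^2-\delta\,dy^2+\tfrac\delta{n-2}\eta .
\]
The covector $\xi=q\,du+2\,dy+\frac2q\,dv$ is null, and
\[
\xi^2-(q\,du+2\,dy)^2=4\,du\,dv+\tfrac8q\,dy\,dv+\tfrac4{q^2}\,dv^2
\]
has norm at most $C$. So $\Lambda_q^*A$ is within $C\delta$ of a nonnegative combination of $\xi^2$ and $du^2$. Apply Lemma~\ref{L:margin}(i) and (iv).
\end{proof}

From now on $\delta$ is small in terms of $n$, and $C_a$ denotes constants depending only on $n$, $a$ and $\delta$. The constants $c,C$ remain independent of $\delta$.

\begin{proposition}[A linear field with hidden negative energy]\label{P:pattern}
There is a constant form $P$ with $|P|\le C$ and $\mg_\eta(P)\ge c$ having the following property. For every $a\in(0,1)$ and every integer $N\ge4$ there are smooth symmetric tensor fields $H,\Sigma$ on $\R^n$, Borel functions $0\le\kappa_*\le\kappa$, and a smooth family $(\Psi_s)_{s\in[0,1]}$ of diffeomorphisms with $\Psi_0=\id$, such that:
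\begin{itemize}
\item[(i)] $\Lin H=P+\Sigma$, with $\|H\|_{C^2}\le CN^6$ and $|\Sigma|\le C\kappa$;
\item[(ii)] the map $(s,x)\mapsto\Psi_s(x)-x$ has $C^2$ norm at most $C_a$. Moreover $|\Psi_s^*\eta-\eta|\le a$ and $\Sigma(\Psi_s(x))=\Sigma(x)$;
\item[(iii)] if $\kappa(x)>0$, there is a Lorentz transformation $\Lambda$, depending on $(s,x)$, with $|\p\Psi_s(x)-\Lambda|\le C_a/N$ and
\[
\mg_\eta(\Lambda^*\Sigma(x))\ge
\begin{cases}-C\kappa(x)&\text{for all }s,\\ -C(\delta\kappa+\kappa_*)(x)&\text{for }s=1;\end{cases}
\]
\item[(iv)] on every ball of radius at least $N$, the mean of $\kappa$ is at most $C$ and the mean of $\kappa_*$ is at most $C\delta$.
\end{itemize}
\end{proposition}

\begin{proof}
For $i=0,1,2$, rotate the $(x^1,x^2)$-plane by the angle $2\pi i/3$. This turns $(u,v,y)$ into coordinates $(u_i,v_i,y_i)$ and $A$ into a form $A_i$, and leaves $z$ unchanged. Put
\[
P:=-\sum_iA_i=\sum_idu_i^2-\delta\sum_iR_{dy_i}.
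\]
By Lemma~\ref{L:margin}(iv), $\mg_\eta(P)\ge c$ for small $\delta$.

We use the staggered null planes
\[
\Pi_{ijk}:=\{u_i=j+k/N,\ z=3k+i\},\qquad j,k\in\Z .
\]
Fix $0\le\zeta\in C_c^\infty((-1,1))$ with $\sum_{l\in\Z}\zeta(\cdot-l)\equiv1$, so that $\int\zeta=1$. Define
\[
\kappa_i(u_i,z):=3N^2\sum_{j,k}\zeta\big(N(u_i-j)-k\big)\,\zeta\big(N(z-3k-i)\big).
\]
This function is $1$-periodic in $u_i$ and $3N$-periodic in $z$. It vanishes unless $(u_i,z)$ is within $1/N$, in each variable, of one of the planes $\Pi_{ijk}$. For every fixed $u_i$, its mean in $z$ is
\[
\sum_{k=0}^{N-1}\sum_{j\in\Z}\zeta(Nu_i-Nj-k)=1 .
\]
Hence $\p_z^2\phi_i=\kappa_i-1$ has a unique solution $\phi_i(u_i,z)$ which is $3N$-periodic with zero mean in $z$. Since $|\p_{u_i}^l\kappa_i|\le CN^{2+l}$ for $l\le2$, integrating twice over a period gives $\|\phi_i\|_{C^2}\le CN^6$.

Set $H:=\sum_i2\phi_iA_i$, $\Sigma:=\sum_i\kappa_iA_i$ and $\kappa:=\sum_i\kappa_i$. The covector $d\phi_i$ is orthogonal to both $du_i$ and $dy_i$, and $\Box\phi_i=-\p_z^2\phi_i$. Lemma~\ref{L:perturb}(ii) gives $\Lin H=\sum_i(\kappa_i-1)A_i$, which proves (i).

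Take $\Theta_s$ and $p$ from Lemma~\ref{L:corrugation}. The boxes
\[
\{|u_i-j-k/N|\le\tfrac14,\ |z-3k-i|\le\tfrac14\}
\]
are pairwise disjoint. On each of them let $\Psi_s$ be the corresponding rotated and translated copy of $\Theta_s$, and elsewhere let $\Psi_s=\id$. On such a box $\Sigma=\kappa_i(u_i,z)A_i$, and $\Psi_s$ preserves $u_i$ and $z$. This proves (ii).

If $\kappa_i(x)>0$, then $x$ is within $C/N$ of some $\Pi_{ijk}$. So $\p\Psi_s(x)$ is within $C_a/N$ of the null rotation with parameter $sp(y_i)$ in the coordinates $(u_i,v_i,y_i)$. Lemma~\ref{L:algebra} now gives (iii), with
\[
\kappa_*:=\sum_i\kappa_i\,1_{\{\delta p(y_i)^2<2\}}.
\]
The $i$-th summands of $\kappa$ and $\kappa_*$ depend only on $(u_i,y_i,z)$, with periods $(1,1,3N)$. Their means are $1$ and at most $\delta$ respectively, and (iv) follows.
\end{proof}

\section{A thin tube supplies positive energy}\label{S:tube}

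For $T\ge1$ let $Z:=\{|t|<T,\ \rho<1\}$. Given a radius $r$, we call $\{|t|\le T,\ \rho\le r\}$ the {\bf core} of $Z$. The next result adds energy of size $\mu$ to the inner half $\frac12Z$, and leaves only a small fraction of it as a visible violation in the core. The exponents of $N$ are not optimized. What matters is that the dependence on $N$ is polynomial.

\begin{proposition}[Local supply of energy]\label{P:tube}
There is $c_1=c_1(n)>0$ with the following property. Let $a\in(0,c_0/4)$, let $N\ge C_a$ be an integer, and let $T\ge C$ and $\Gamma\ge1$. Let $\mu>0$ be small enough in terms of these data and $\delta$, and define the core radius by $r^{d-2}=N^{13}\mu$. Then there are a smooth symmetric tensor $h$ with compact support in $Z$, and a diffeomorphism $\Theta$ equal to the identity outside a compact subset of the interior of the core, such that:
\begin{itemize}
\item[(i)] $|h|\le1/N$ and $\int(|h|^2+|\p h|^2)\le C\mu T$. Outside the core, $|\p^jh|\le C\mu\rho^{-d}$ for $j\le2$.
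\item[(ii)] At a point of $Z$ outside the core where $g$ is $\Gamma\mu$-flat,
\[
\mg(g+h)\ge\mg(g)+c_1\mu\,1_{\frac12Z}-C\mu/T .
\]
\item[(iii)] If $g$ is $\Gamma\mu$-flat throughout the core, then $g':=\Theta^*(g+h)$ satisfies there $|g'-g|\le2a$ and
\begin{gather*}
\int_{\rm core}\big(|g'-g|^2+|\p(g'-g)|^2\big)\le C_aN^{27}\mu T,\\
\int_{\rm core}\big(\Gamma\mu-\mg(g')\big)_+\le C\delta\mu T .
\end{gather*}
Moreover $|g'-g|\le C_a/N$ at each point of the core where $\mg(g')\le\Gamma\mu$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $\alpha:=N^{-13}$ and $\lambda:=N^7$, so that $\mu=\alpha r^{d-2}$. We take $N$ large compared with all constants $C_a$ which occur. The symbol $o(1)$ refers to $\mu\to0$ with the other data fixed. Since $d\ge3$, we then have $r\to0$.

{\sc Step 1: The Newtonian potential.}
Fix radial functions $\chi,\psi\ge0$, smooth and compactly supported in the open unit ball of $\R^d$. We require $\chi\le1$, $\chi=1$ for $\rho\le\frac12$, and $\int\psi=1$. With $\rho_r:=(r^2+\rho^2)^{1/2}$, define
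\[
w:=\chi\cdot\big(\rho_r^{1/2-d}+r^{1/2}\rho_r^{-1/2-d}\big),\qquad \bar w:=\int_{\R^d}w .
\]
Then $\bar w\le C$ and $w\le C\rho_r^{-d}$, while $w\ge1$ for $\rho\le\frac12$. The two singular terms in $w$ will dominate the errors near the axis. The right side of
\[
\Delta\varphi=w-\bar w\,r^{-d}\psi(\vec x/r)
\]
is radial and has integral zero. So there is a smooth radial solution $\varphi$ with compact support in the unit ball. Integrating the radial equation gives $|\varphi'|\le C\rho\,\rho_r^{-d}$, and therefore
\begin{equation}\label{phi}
|\p^j\varphi|\le C\rho_r^{2-d-j},\qquad j=0,1,2 .
\end{equation}

Let $\vartheta(t):=\vartheta_0(t/T)^{4d}$, where $\vartheta_0\in C_c^\infty((-1,1))$ takes values in $[0,1]$ and equals one on $[-\frac12,\frac12]$. Then $|\vartheta'|+|\vartheta''|\le CT^{-1}\vartheta^{1-1/(2d)}$. Since $(d-1)/(1-\frac1{2d})\le d-\frac12$, Young's inequality gives on $Z$
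\begin{equation}\label{cutoff}
(|\vartheta'|+|\vartheta''|)\rho_r^{1-d}\le CT^{-1}(\vartheta\rho_r^{1/2-d}+1)\le CT^{-1}(\vartheta w+1).
\end{equation}
Put $h_0:=2\mu\vartheta\varphi B$. By Lemma~\ref{L:perturb}(ii) and \eqref{phi},
\begin{equation}\label{Lh0}
|\Lin h_0-\mu\vartheta(\Delta\varphi)B|\le C\mu(|\vartheta'|+|\vartheta''|)\rho_r^{1-d}.
\end{equation}
From \eqref{phi} and \eqref{cutoff} we also get, for $j\le2$,
\begin{equation}\label{h0}
|\p^jh_0|\le C\mu\rho_r^{2-j}\min\{\rho_r^{-d},\ \vartheta\rho_r^{-d}+1\}.
\end{equation}

{\sc Step 2: The tensor $h$.}
Take $P,H,\Sigma,\kappa,\kappa_*,\Psi_s$ from Proposition~\ref{P:pattern}. Choose $C_0=C_0(n)$ so large that $\mg_\eta(C_0P-\bar wB)\ge1$. Define
\[
Y(x):=\vartheta(t)\psi(\vec x/r),\qquad h_1(x):=C_0\alpha\lambda^{-2}Y(x)H(\lambda x/r),
\]
and $h:=h_0+h_1$. The tensor $h_1$ is supported in the core, and $|\p^jY|\le Cr^{-j}$ for $j\le2$. On the core we therefore have
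\begin{gather}
|\p^jh|\le C\alpha N^6r^{-j}\qquad(j\le2),\label{hcore}\\
\big|\Lin h_1-C_0\alpha r^{-2}Y\big(P+\Sigma(\lambda x/r)\big)\big|\le C\alpha r^{-2}N^6/\lambda .\label{Lh1}
\end{gather}
The core has volume at most $CTr^d$, and $\mu^2\int\rho_r^{2-2d}\,d\vec x\le C\mu\alpha$. Thus \eqref{h0} and \eqref{hcore} give (i).

{\sc Step 3: Outside the core.}
Here $h=h_0$ and $\Delta\varphi=w$. Since $\mu\rho_r^{2-d}=\alpha(r/\rho_r)^{d-2}\le\alpha(r/\rho_r)^{1/2}$, estimate \eqref{h0} yields
\[
|h||\p^2h|+|\p h|^2\le C\mu^2(\vartheta\rho_r^{2-2d}+1)\le C\mu(\alpha\vartheta w+\mu).
\]
Since $\mu r^{-1/2}=\alpha r^{d-5/2}\to0$, it also yields
\[
|h|+|\p h|+|\p^2h|\le C\mu r^{-1/2}(\vartheta w+1)=o(1)(\vartheta w+1).
\]
Combine these two bounds with \eqref{cutoff}, \eqref{Lh0} and Lemma~\ref{L:perturb}(i). For small $\mu$ we obtain
\[
|\Rc^{g+h}-\Rc^g-\mu\vartheta wB|\le C\mu(\alpha+T^{-1})\vartheta w+C\mu/T .
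\]
By Lemma~\ref{L:margin}(ii), the number $\mg_{g+h}(\Rc^g)$ differs from $\mg(g)$ by at most $C\Gamma\mu|h|=o(1)\mu(\vartheta w+1)$. Since $\mg_{g+h}(B)\ge c$, superadditivity gives, for large $N$ and $T$,
\[
\mg(g+h)\ge\mg(g)+c_1\mu\vartheta w-C\mu/T .
\]
As $\vartheta w\ge1$ on $\frac12Z$, this proves (ii).

{\sc Step 4: The core, before changing coordinates.}
Define $R$ on the core by
\begin{equation}\label{split Ricci}
\alpha^{-1}r^2\,\Rc^{g+h}=R+C_0Y\,\Sigma(\lambda x/r).
\end{equation}
Recall that $\mu r^{-d}=\alpha r^{-2}$. Relative to this size, the errors are as follows. By \eqref{hcore}, the quadratic error in Lemma~\ref{L:perturb}(i) is at most $C\alpha N^{12}=C/N$. The error in \eqref{Lh1} is at most $CN^6/\lambda=C/N$. The error in \eqref{Lh0} is at most $Cr$, and all terms involving $\Gamma\mu$, including $\Rc^g$, are $o(1)$. Hence
\[
\big|R-r^d\vartheta wB-Y(C_0P-\bar wB)\big|\le C/N .
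\]
In particular $|R|\le C$. Since $|g+h-\eta|\le2/N$, Lemma~\ref{L:margin} gives
\begin{equation}\label{good part}
\mg_{g+h}(R)\ge Y-C/N .
\end{equation}

{\sc Step 5: The change of coordinates.}
Fix a smooth $\sigma_0:\R\to[0,1]$ which vanishes on $(-\infty,1]$ and equals one on $[2,\infty)$. Put
\[
\sigma:=\sigma_0(Y/\delta),\qquad\Theta(x):=\tfrac r\lambda\Psi_{\sigma(x)}\big(\tfrac\lambda rx\big),\qquad\Omega:=\{Y>\delta\}.
\]
The set $\Omega$ is relatively compact in the interior of the core. Outside it, $\Theta$ agrees with the identity together with all its derivatives. Since $|\p^j\sigma|\le C_ar^{-j}$ for $j\le2$, Proposition~\ref{P:pattern}(ii) gives
\begin{equation}\label{Theta}
\begin{gathered}
|\Theta-\id|\le C_ar/\lambda,\qquad|\p^2\Theta|\le C_a\lambda/r,\\
|\p\Theta(x)-(\p\Psi_{\sigma(x)})(\lambda x/r)|\le C_a/\lambda .
\end{gathered}
\end{equation}
Thus $|\Theta^*\eta-\eta|\le a+C_a/\lambda$. So $\Theta$ is a local diffeomorphism, with $|\p\Theta|+|(\p\Theta)^{-1}|\le C_a$. It is proper, hence a covering of $\R^n$, hence a diffeomorphism. It follows that $\Theta(\Omega)=\Omega$.

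We have $|g'-\Theta^*\eta|\le C_a/N$, so $|g'-g|\le2a$. By \eqref{hcore} and \eqref{Theta}, $|\p(g'-g)|\le C_a\lambda/r$. The first integral in (iii) is thus at most $C_a\lambda^2r^{d-2}T=C_aN^{27}\mu T$.

{\sc Step 6: The core, after changing coordinates.}
In this step $\Sigma,\kappa,\kappa_*$ are evaluated at $\lambda x/r$. We claim that on the core
\begin{equation}\label{claim}
\alpha^{-1}r^2\,\mg(g')\ge-C(\delta+\delta\kappa+\kappa_*).
\end{equation}
If $x\notin\Omega$, then $Y(x)\le\delta$ and $g'$ has the same $2$-jet as $g+h$. So \eqref{claim} follows from \eqref{split Ricci} and \eqref{good part}. At such points $|g'-g|\le1/N$.

Let $x\in\Omega$. We have $\Rc^{g'}=\Theta^*\Rc^{g+h}$, and $\Sigma$ is unchanged by composition with $\Psi_s$. Therefore
\[
\alpha^{-1}r^2\,\Rc^{g'}=\Theta^*R+C_0\,Y(\Theta(x))\,(\p\Theta)^*\Sigma .
\]
Since $\Theta(x)\in\Omega$, estimate \eqref{good part} and Lemma~\ref{L:margin}(iii) give $\mg_{g'}(\Theta^*R)\ge\delta/C_a$. If $\kappa=0$, it follows that $\mg(g')\ge\alpha r^{-2}\delta/C_a$, and this exceeds $\Gamma\mu$ for small $\mu$.

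If $\kappa>0$, then $\p\Theta$ is within $C_a/N$ of the Lorentz transformation $\Lambda$ from Proposition~\ref{P:pattern}(iii). Consequently $|g'-g|\le C_a/N$, and
\[
\mg_{g'}\big((\p\Theta)^*\Sigma\big)\ge\mg_\eta(\Lambda^*\Sigma)-C_a\kappa/N .
\]
When $\sigma(x)=1$, the right side is at least $-C(\delta\kappa+\kappa_*)$. When $\sigma(x)<1$, it is at least $-C\kappa$, and $Y(\Theta(x))\le2\delta+C_a/\lambda\le3\delta$. In both cases \eqref{claim} follows.

We have also seen that $|g'-g|\le C_a/N$ wherever $\mg(g')\le\Gamma\mu$. Finally, cover the core by $CT/r$ balls of radius $r$. The map $x\mapsto\lambda x/r$ sends them to balls of radius $\lambda\ge N$. So \eqref{claim} and Proposition~\ref{P:pattern}(iv) bound the second integral in (iii) by
\[
C\big(\delta\alpha r^{-2}+\Gamma\mu\big)r^dT=C(\delta+o(1))\mu T .\qedhere
\]
\end{proof}

\section{The violation can be halved}\label{S:stage}

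Fix a smooth reference spacetime $(M,\bar g)$ and a smooth vector field $F$ with $\bar g(F,F)=1$. Norms, volumes, balls and margins on $M$ now refer to the Riemannian metric $\tilde g:=2\,\bar g(F,\cdot)^2-\bar g$, whose connection is $\tilde\nabla$. Decrease $c_0$ if necessary, so that if $|g-\bar g|\le c_0$, then every $g$-orthonormal frame with first vector parallel to $F$ is $\tilde g$-orthonormal up to a distortion factor $\frac32$.

Fix an open set $U\subset M$ and $K\ge0$. For a metric $g$ which is smooth on $U$, and for $V\subset U$, define the {\bf bad set} and the {\bf defect} by
\[
\Bad(g):=\{x\in U:\mg(g)\le K\},\qquad\Def(g,V):=\int_V\big(K-\mg(g)\big)_+\,d\vol .
\]
The bad set is closed in $U$. In the next proof $\delta$ is fixed in terms of $n$, after which $C_a$ depends only on $n$ and $a$.

\begin{proposition}[One stage of the construction]\label{P:stage}
For each $a\in(0,c_0]$ there is $C_a$ with the following property. Let $g$ be smooth on $U$ with $|g-\bar g|\le c_0$. Let $E\subset U$ be compact, and let $W\subset U$ be an open set containing $E\cap\Bad(g)$. Let $\Def>0$ satisfy
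\[
\Def(g,U)\le\Def,\qquad\Def(g,U\setminus E)\le\Def/4 .
\]
Then for every integer $N\ge C_a$ there is a metric $g'$ such that:
\begin{itemize}
\item[(i)] $g'-g$ is smooth with compact support in $W$. Moreover $|g'-g|\le a$ everywhere, and $|g'-g|\le C_a/N$ on $\Bad(g')$;
\item[(ii)] $\int|\tilde\nabla(g'-g)|^2\le C_aN^{27}\Def$;
\item[(iii)] $\Def(g',U)\le\Def/2$;
\item[(iv)] $E\cap\Bad(g')$ is covered by finitely many open balls whose radii satisfy $\sum_lr_l^{n-2}\le CN^{13}\Def$.
\end{itemize}
\end{proposition}

\begin{proof}
{\sc Set up.}
We may assume that $W$ is relatively compact in $U$. Choose $\beta>0$ with $\beta\,\vol(W)\le\Def$. Choose $\chi\in C_c(W)$ with values in $[0,1]$ which equals one on $E\cap\Bad(g)$. Put
\[
f:=\chi\cdot\big((K-\mg(g))_++\beta\big),\qquad\bar f:=(\max f+\beta)/c_1 .
\]
Then $\int f\le2\Def$. The continuous function $\mg(g)+f-K$ is positive on $E$, so it is at least some $\iota>0$ there. We shall choose $T$ large in terms of these data, and then a scale $\tau>0$ small in terms of everything else.

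For $x\in W$, pick a $g$-orthonormal frame $(e_l)$ at $x$ with $e_0$ a positive multiple of $F$. Let $\Phi_x(X):=\exp^g_x(\tau\sum_lX^le_l)$. As $\tau\to0$, the following hold uniformly in $x$ and on bounded subsets of $\R^n$. The metric $\tau^{-2}\Phi_x^*g$ is $O(\tau^2)$-flat. The norm of $\tau^{-2}\Phi_x^*\tilde g$ is within a factor two of the Euclidean one, and its Christoffel symbols are $O(\tau)$. If $\Phi_x(2Z)$ meets $\Phi_y(2Z)$, then $\Phi_y^{-1}\circ\Phi_x$ is $O(\tau)$-close in $C^3$ to a Euclidean motion whose linear part fixes $\p_t$. Passing to these rescaled coordinates multiplies margins by $\tau^2$.

{\sc Covering by cylinders with separated axes.}
Choose a maximal family of points $x_j'\in\spt f$ for which the sets $\Phi_{x_j'}(\frac1{10}Z)$ are disjoint. By maximality, the sets $\Phi_{x_j'}(\frac14Z)$ cover $\spt f$. By comparing volumes, each $\Phi_{x_j'}(2Z)$ meets at most $C$ others, with $C$ independent of $T$.

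Now replace the centres one at a time by points $x_j=\Phi_{x_j'}(0,\vec x_j)$ with $|\vec x_j|<\frac1{10}$. We want the tubes
\begin{equation}\label{tubes}
\Phi_{x_j}\big(\{|t|\le T,\ \rho\le\rho_1\}\big)
\end{equation}
to be pairwise disjoint. Each of the at most $C$ earlier neighbours excludes only the values of $\vec x_j$ in a ball of radius $C\rho_1$. So this can be done with $\rho_1=\rho_1(n)>0$.

For small $\tau$ the cylinders $Z_j:=\Phi_{x_j}(Z)$ lie in $W$ and overlap at most $C$ times. Their inner halves $\Phi_{x_j}(\frac12Z)$ cover $\spt f$. Put
\[
f_j:=(f(x_j)+\beta)/c_1\in[\beta/c_1,\bar f],\qquad\mu_j:=\tau^2f_j .
\]
By uniform continuity, $f\le c_1f_j\le f+2\beta$ on $Z_j$ for small $\tau$. Hence
\begin{equation}\label{total mass}
\tau^{n-2}\sum_j\mu_jT\le C\sum_jf_j\,\vol(Z_j)\le C\Def .
\end{equation}

{\sc The new metric.}
Apply Proposition~\ref{P:tube} with parameters $a/10$, $N$, $T$ and $\mu_j$. Transport the resulting tensor by $\tau^2(\Phi_{x_j})_*$, and the diffeomorphism by conjugation with $\Phi_{x_j}$. Call the results $h_j$ and $\Theta_j$. For small $\tau$ each core lies inside its tube \eqref{tubes}, so the $\Theta_j$ have disjoint supports. Let $\Theta$ be their composition, and define
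\[
g':=\Theta^*\Big(g+\sum_jh_j\Big).
\]

We must specify $\Gamma$. Outside its own tube \eqref{tubes}, each $h_i$ has rescaled $C^2$ norm at most $C\mu_i$, by Proposition~\ref{P:tube}(i). The ratios $\mu_i/\mu_j$ and $\tau^2/\mu_j$ are bounded independently of $\tau$. So there is $\Gamma$, independent of $\tau$, with $\tau^2K\le\Gamma\mu_j$ for all $j$ and with the following property. At a point $x\in\overline{Z_j}$, add to $g$ any collection of the $h_i$ whose tubes do not contain $x$. The result is $\Gamma\mu_j$-flat at $x$ in the $j$-th rescaled coordinates.

{\sc Outside the cores.}
At a point $x$ outside all cores, add the tensors $h_j$ with $x\in Z_j$ one at a time. Keep for last the one, if any, whose tube contains $x$. Proposition~\ref{P:tube}(ii) applies at each addition, and gives
\[
\mg(g')\ge\mg(g)+f-C\bar f\,T^{-1}1_W .
\]
Choose $T$ so that $C\bar f/T<\iota$ and $C\bar f\,\vol(W)/T\le\Def/8$. Then $E\cap\Bad(g')$ is contained in the union of the cores. The defect of $g'$ outside this union is at most $\Def/4+\Def/8$. Also $|g'-g|\le C/N$ there.

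{\sc In the cores.}
In the $j$-th core, apply Proposition~\ref{P:tube}(iii) to the metric $g+\sum_{i\ne j}h_i$, which differs from $g$ by $O(\tau^2)$ there. Since $\tau^2K\le\Gamma\mu_j$, this completes the proof of (i).

Integrals of margins, and of squared first derivatives of the metric, both scale by $\tau^{n-2}$. By \eqref{total mass}, the defect of $g'$ in the cores is at most $C\delta\Def$. We fix $\delta=\delta(n)$ so that this is at most $\Def/8$, which proves (iii). In the same way, (ii) follows from \eqref{total mass}, the bounded overlap, and the integral bounds in Proposition~\ref{P:tube}(i) and (iii).

Finally, let $r_j$ be the $j$-th core radius. This core is covered by $CT/r_j$ balls of radius $C\tau r_j$. They contribute at most
\[
CT\tau^{n-2}r_j^{d-2}=CN^{13}\tau^{n-2}\mu_jT
\]
to the sum in (iv). So (iv) follows from \eqref{total mass}.
\end{proof}

\section{The energy conditions hold in the limit}\label{S:iteration}

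We keep the notation of Section~\ref{S:stage}. For the splitting problem it is essential that the sequence $(\eps_k)$ below does not depend on $g_0$.

\begin{theorem}[Iteration]\label{T:iteration}
For each $\eps\in(0,c_0/2]$ there are numbers $\eps\ge\eps_0>\eps_1>\cdots\to0$, depending only on $n$ and $\eps$, with the following property. Let $g_0$ be a continuous metric on $M$, smooth on $U$, with $|g_0-\bar g|\le c_0/2$. Let $\emptyset=E_0\subset E_1\subset\cdots$ be compact sets exhausting $U$, each contained in the interior of the next, such that
\[
\Def(g_0,U\setminus E_k)=O(2^{-k}).
\]
Then there are metrics $g_k$ and $g$, and a relatively closed set $S\subset U$ with $\Ha^{n-2}(S)=0$, such that:
\begin{itemize}
\item[(i)] $g_k-g_0$ is smooth with compact support in $U$, and converges to $g-g_0$ uniformly and in $W^{1,2}_{loc}(M)$. Moreover $\Def(g_k,U)\to0$;
\item[(ii)] $|g-g_0|\le\eps_k$ outside $E_k$, for every $k\ge0$;
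\item[(iii)] on $U\setminus S$ the metric $g$ is smooth and $\mg(g)>K$.
\end{itemize}
\end{theorem}

\begin{proof}
{\sc Parameters.}
Let $C_a\ge1$ be the constants of Proposition~\ref{P:stage}. Choose a nonincreasing sequence $a_k\to0$ with $a_0=\eps/2$ and $C_{a_k}\le C_{a_0}+k$. This is achieved by repeating each of the values $2^{-l}a_0$ sufficiently often. Put
\[
N_k:=\big\lceil8(C_{a_0}+k)(k+1)^2/\eps\big\rceil,\qquad b_k:=\frac{\eps}{4(k+1)^2},\qquad\eps_k:=a_k+\sum_{j\ge k}b_j .
\]
Then $N_k\ge C_{a_k}$, $C_{a_k}/N_k<b_k$ and $\eps_0\le\eps$. Both $N_k$ and $C_{a_k}$ grow at most polynomially. Choose $\Def_0>0$ so that $\Def_k:=2^{-k}\Def_0$ satisfies $\Def(g_0,U\setminus E_k)\le\Def_k/4$ for all $k$.

{\sc Induction.}
We construct metrics $g_k$ and open sets $W_k$, starting from $W_0=U$, such that
\[
g_k=g_0\ \text{ outside }E_k,\qquad\Def(g_k,U)\le\Def_k,\qquad\Bad(g_k)\subset W_k .
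\]
Given these, apply Proposition~\ref{P:stage} to $g_k$ with the data $a_k$, $N_k$, $\Def_k$, $E=E_k$ and $W=W_k\cap{\rm int}\,E_{k+1}$. Call the result $g_{k+1}$, and let $O_k$ be the union of the balls in part (iv).

The set $\Bad(g_{k+1})$ is closed in $U$. It lies in $W_k$, because the change has compact support there. By parts (i) and (iv), it is thus contained in the open set
\begin{equation}\label{open set}
W_k\cap\{|g_{k+1}-g_k|<b_k\}\cap\big(O_k\cup(U\setminus E_k)\big).
\end{equation}
Let $W_{k+1}$ be an open neighbourhood of $\Bad(g_{k+1})$ whose closure in $U$ lies in \eqref{open set}.

At a given point $x$, the increment $|g_{j+1}-g_j|$ is at most $b_j$ if $x\in W_{j+1}$. It is at most $a_j$ if $x\in W_j\setminus W_{j+1}$, and zero if $x\notin W_j$. The sets $W_j$ decrease, so the second case occurs for at most one index $j$. Therefore
\begin{equation}\label{tail}
\sum_{j=k}^{l}|g_{j+1}-g_j|\le\eps_k\qquad\forall\,l\ge k .
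\end{equation}
In particular $|g_{l+1}-\bar g|\le c_0$, so the induction can continue.

{\sc The limit.}
By \eqref{tail}, the $g_k$ converge uniformly to a continuous metric $g$, and (ii) holds. By Proposition~\ref{P:stage}(ii),
\[
\sum_k\|\tilde\nabla(g_{k+1}-g_k)\|_{L^2}\le\sum_k\big(C_{a_k}N_k^{27}2^{-k}\Def_0\big)^{1/2}<\infty ,
\]
which completes (i).

The set $S:=\bigcap_kW_k$ is closed in $U$. For $k\ge j$ we have $S\cap E_j\subset O_k$. The radii of the balls forming $O_k$ satisfy $\sum_lr_l^{n-2}\le CN_k^{13}2^{-k}\Def_0$, and this tends to zero. Hence $\Ha^{n-2}(S)=0$.

Each point of $U\setminus S$ has a neighbourhood disjoint from some $W_k$. On that neighbourhood $g=g_k$ and $\mg(g_k)>K$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:dense}]
Take $\bar g=g_0$. All Riemannian metrics are equivalent on $\overline U$, so we may measure norms with $\tilde g$ and assume $\eps\le c_0/2$. The function $\mg(g_0)$ is bounded on $U$. So any exhaustion with $\vol(U\setminus E_k)\le2^{-k}\vol(U)$ satisfies the hypothesis of Theorem~\ref{T:iteration}. That theorem gives the first two assertions.

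Lemma~\ref{L:closed} gives the energy conditions on $U$. If $\mg(g_0)\ge0$ outside $U$, then the integral of $(-\mg(g_k))_+$ over $M$ is at most $\Def(g_k,U)$. The same lemma then applies on all of $M$.
\end{proof}

\section{The spacetime does not split}\label{S:nosplit}

\begin{proof}[Proof of Theorem \ref{T:line}]
{\sc The metric.}
We first work on the torus $\R^n/(4\Z)^n$ with $\bar g=\eta$ and $F=\p_t$. Let $\rho$ be the distance from $\vec x$ to the origin in ${\mathbf T}^d=\R^d/(4\Z)^d$. Put $U:=\{\rho>0\}$, $E_0:=\emptyset$ and $E_k:=\{\rho\ge2^{-k}\}$ for $k\ge1$. Let $(\eps_k)$ be the sequence which Theorem~\ref{T:iteration} provides for $\eps=c_0/8$.

Fix a smooth nondecreasing $\chi$ which vanishes on $[0,\frac14]$ and equals one on $[\frac12,\infty)$. Define
\[
\omega(\rho):=4\sum_{k\ge0}(\eps_k-\eps_{k+1})\chi(2^k\rho),\qquad g_0:=\big(1-\omega(\rho)\big)dt^2-|d\vec x|^2 .
\]
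The function $\omega$ is continuous and nondecreasing, vanishes only at $\rho=0$, and is at most $c_0/2$. It satisfies $\omega\ge4\eps_k$ on $E_{k+1}$. Since $d\ge3$, the series converges in $W^{1,2}\cap W^{2,1}$. On $U$ the metric $g_0$ is smooth, with $|\p^jg_0|\le C\rho^{-j}$ for $j\le2$. Hence $|\mg(g_0)|\le C\rho^{-2}$, and
\[
\Def(g_0,U\setminus E_k)=O(2^{-k(d-2)})=O(2^{-k}).
\]

Let $g$ be the metric given by Theorem~\ref{T:iteration}, lifted to $M=\R\times{\mathbf T}^d$. It is a Geroch--Traschen metric with $|g-\eta|\le c_0$, and $g=\eta$ on the axis $\{\rho=0\}$. On $E_{k+1}\setminus E_k$ we have $|g-g_0|\le\eps_k\le\omega/4$. As quadratic forms on $M$, therefore,
\begin{equation}\label{upper bound}
g\le\big(1-\tfrac12\omega(\rho)\big)dt^2-\tfrac12|d\vec x|^2 .
\end{equation}
Causal curves thus have $|d\vec x/dt|\le\sqrt2$. So the level sets of $t$ are Cauchy hypersurfaces, and $g$ is globally hyperbolic.

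The axis has zero volume, so Lemma~\ref{L:closed} applies on the whole torus. Since $g(X,X)\le|X|^2$, it gives the first assertion of the theorem. The second follows from Theorem~\ref{T:iteration}(iii), once we add the axis to the singular set. This makes the singular set closed, and the axis is $\Ha^{n-2}$-null because $n\ge4$.

{\sc The line.}
For $y$ in the causal future of $x$, define the delay
\[
{\sf d}(x,y):=t(y)-t(x)-\ell(x,y).
\]
By \eqref{upper bound} it is nonnegative. The curve $\gamma_t=(t,0)$ has unit speed, so the delay vanishes between its points. Thus $\gamma$ is a complete timelike line.

{\sc Uniqueness.}
Straight segments with $|d\vec x/dt|\le\frac12$ are timelike. Travel from $x$ to the axis along such a segment, follow the axis, and leave it along another. This shows that
\begin{equation}\label{delay above}
{\sf d}(x,y)\le2\rho(x)+2\rho(y)\qquad\text{if }\ t(y)-t(x)\ge2\rho(x)+2\rho(y).
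\end{equation}
On the other hand, a causal curve from $x$ remains in $\{\rho\ge\rho(x)/2\}$ for coordinate time at least $\rho(x)/3$. With $\phi(\rho):=\frac14\min\{1,\rho/3\}\,\omega(\rho/2)$, estimate \eqref{upper bound} gives
\begin{equation}\label{delay below}
{\sf d}(x,y)\ge\phi(\rho(x))\qquad\text{if }\ t(y)-t(x)\ge1 .
\end{equation}
The function $\phi$ is nondecreasing, and positive for $\rho>0$.

Let $\sigma$ be any complete timelike line. The delay is additive along $\sigma$, and $t(\sigma_{j+1})-t(\sigma_j)\ge1$. For large $k$, estimates \eqref{delay above} and \eqref{delay below} give
\[
\sum_{j=-k}^{k-1}\phi(\rho(\sigma_j))\le{\sf d}(\sigma_{-k},\sigma_k)\le2\rho(\sigma_{-k})+2\rho(\sigma_k).
\]
The right side is bounded, so the series converges and $\rho(\sigma_{\pm k})\to0$. But then the right side tends to zero, which forces $\rho(\sigma_0)=0$. Shifting the parameter shows that all of $\sigma$ lies on the axis. There $\ell$ is the difference of the $t$-coordinates, so $\sigma$ is a shift of $\gamma$.
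\end{proof}

\begin{proof}[Proof of Corollary \ref{C:physics}]
In each case we apply Theorem~\ref{T:dense} with $K=0$. We take $\eps$ so small that causal curves have bounded coordinate speed and $\p_t$ is uniformly timelike. The level sets of $t$ are then Cauchy hypersurfaces.

(i) Let $g_0=dt^2-f(t)^2|d\vec x|^2$, where $f>0$ is smooth, equals $(1-t)^{2/d}$ for $|t|\le\frac12$, and equals one for $|t|\ge1$. For $|t|\le\frac12$ this is a dust cosmology, and $\{t=0\}$ has mean curvature $-2$. Take $U=\{\frac12<|t|<1\}$.

(ii) Use the same formula on $\R^n$, with a smooth function $f(t,\vec x)>0$. Let $f=(1-t)^{2/d}$ on $Q:=\{|t|\le\frac12,\ \rho\le2d\}$, and $f=1$ outside $Q':=\{|t|<1,\ \rho<3d\}$. The sphere $\{t=0,\ \rho=d\}$ has null expansions $(d-1)(-2\pm1)/d<0$, so it is trapped. Take $U=Q'\setminus Q$.

(iii) Let $g_0=f\,dt^2-f^{-1}d\rho^2-\rho^2g_{{\mathbf S}^{d-1}}$. Here $f(\rho)\ge1$ is smooth, equals one near $\rho=0$, and equals $1+\rho^{2-d}$ for $\rho\ge1$. Apply Theorem~\ref{T:dense} on $(\R/\Z)\times\R^d$ with $U=\{\rho<1\}$, and lift the result.
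\end{proof}

\section{Outlook}

The assumption $n\ge4$ enters in two places. Proposition~\ref{P:pattern} needs the coordinate $z$ transverse to the null rotations. Proposition~\ref{P:tube} needs timelike curves to have codimension at least three. Our method does not decide the cases $n=2,3$.

The construction is also tied to the endpoint of the regularity scale. The strains $a_k$ tend to zero only slowly, and the $W^{1,2}$ norm is the one which scales like the integral of curvature. We obtain neither H\"older continuity nor $W^{1,p}$ bounds with $p>2$. It would be interesting to find the exact modulus of continuity at which counterexamples cease to exist, and the smallest possible dimension of their singular sets.

Finally, the results separate two ways of extending the energy conditions to continuous metrics. Synthetic timelike Ricci bounds are formulated through $\ell$ and the volume alone, and they are stable under uniform limits of smooth metrics \cite{MondinoRyborzSaemann}. Distributional bounds are tested on vector fields which are bounded in a chart, and so they can miss curvature seen by observers whose boost in that chart is unbounded. A splitting theorem for Geroch--Traschen metrics in dimension four or more must use a hypothesis which also sees those observers.

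\end{document}
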